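\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\V}{\mathscr V}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\off}{off}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{State Evolution for Every Matrix:\\ Exact Asymptotics of First Order Methods and Regularized Regression with Deterministic Designs}
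\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact performance formulas in high-dimensional estimation are usually proved for random sensing matrices, or for structured matrices that imitate a random ensemble. We show that the randomness of the data is enough. (1) We give a state evolution for Lipschitz first order methods driven by \emph{arbitrary} deterministic matrices of bounded operator norm. To any prescribed accuracy, the coordinates of the iterates are distributed as the outputs of a bounded-degree computation fed with the data and an explicit Gaussian field. Under a checkable fourth-moment condition, this computation involves one site at a time. (2) For strongly convex regularized least squares with a fixed design and a signal that may also be fixed, we derive $3N$ deterministic equations. They give the laws of the $N$ coordinates of the estimator whenever two explicit matrices pass the same check. (3) We determine the spectral universality class exactly. For differentiable penalties, we also show that the random signs of Dudeja, Sen and Lu can be dropped throughout this class if and only if the limiting estimation error has mean zero.
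\end{abstract}

\section{Introduction}

Many problems in signal processing and statistics ask for a vector $\beta\in\R^N$ given measurements
\begin{equation}\label{eq:glm}
y=g(X\beta,\epsilon),
\end{equation}
where $X$ is a known sensing matrix, $\epsilon$ is noise, and $g$ acts on coordinates. In high dimensions, a well-developed theory gives the limiting distribution of estimators of $\beta$ and of the algorithms that compute them \cite{BM11,BM12,MP17,RSF19,GAK20,Fan22}. Its central tool is a recursion called state evolution. That theory concerns ensembles of random matrices, whereas a user has one matrix. The question behind the literature on universality is what can be said about that matrix.

Dudeja, Sen and Lu \cite{DSL} answered it for $X=J\mathbf S$, where $\mathbf S$ is a diagonal matrix of random signs and every power of $J\T J$ is entrywise within $N^{-1/2+o(1)}$ of a multiple of the identity. For i.i.d.\ signals, such a matrix behaves like a rotationally invariant one with the same spectrum. They found numerically that this can fail without the signs, and asked whether the action of $J$ on the all-ones vector is the only obstruction. They also asked for a theorem resting on deterministic, checkable conditions on the matrix and the signal.

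We approach these questions by describing each matrix directly, without comparison to an ensemble. The description covers matrices that are sparse, coherent or inhomogeneous, and signals that are deterministic. Universality and its failure then appear as special cases.

\subsection{Model, Estimators, and Assumptions}

A \emph{general first order method} (GFOM) \cite{CMWu20} is an iteration
\begin{equation}\label{eq:gfom}
u^t_i=f_{t,i}(z^1_i,\dots,z^{t-1}_i;a_i),\qquad z^t=M_tu^t,\qquad t\in[T],\ i\in[N].
\end{equation}

\begin{assumption}[First Order Method]\label{as:gfom}
The matrices $M_t\in\R^{N\times N}$ are deterministic, with $\|M_t\|_\op\le K$. The data $a_i\in\R^p$ are independent, with $\E\|a_i-\E a_i\|^4\le K$. Each $f_{t,i}$ is $K$-Lipschitz. The numbers $T,p,K$ do not depend on $N$.
\end{assumption}

The $a_i$ need not be identically distributed or centered, and they may have deterministic components. Rectangular matrices are included by padding with zeros. In particular, \eqref{eq:gfom} covers Lipschitz algorithms for \eqref{eq:glm} when $g$ is Lipschitz: take $a_i=(\beta_i,\epsilon_i)$ and let the first step compute $X\beta$.

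For the linear model $y=X\beta+\epsilon$, we also study the regularized least squares (RLS) estimator
\begin{equation}\label{eq:rls}
\hat\beta=\argmin_{x\in\R^N}\ \frac12\|y-Xx\|^2+\sum_{i=1}^N\rho_i(x_i),
\qquad \hat s=X\T(y-X\hat\beta).
\end{equation}

\begin{assumption}[Regression]\label{as:rls}
There are constants $K,\kappa,\sigma>0$ such that the following hold. The matrix $A=X\T X$ satisfies $\|A\|_\op\le K$. Each $\rho_i:\R\to\R\cup\{\infty\}$ is proper, closed and $\kappa$-strongly convex. The noise $\epsilon\sim\mathcal N(0,\sigma^2I)$ is independent of $\beta$. The $\beta_i$ are independent, possibly deterministic, and
\[
\E(\beta_i-\E\beta_i)^4\le K,\qquad \sum_i\E(\beta_i-\argmin\rho_i)^2\le KN.
\]
\end{assumption}

\subsection{Main Results}

All objects are sequences indexed by $N\to\infty$.

\begin{definition}[Sparse and Diffuse Matrices]
A deterministic matrix $B$ with $O(N)$ rows and columns is \emph{bounded} if $\|B\|_\op=O(1)$. It is \emph{sparse} if it is bounded and has $O(1)$ nonzero entries in each row and column. It is \emph{diffuse} if it is bounded and $\sum_{i,j}B_{ij}^4=o(N)$.
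\end{definition}

A bounded matrix is diffuse as soon as its largest entry tends to zero, at any rate.

\begin{definition}[Prediction Error]
For random arrays $x=(x_i)_{i\le N}$ and $x'=(x_i')_{i\le N}$ with entries in $\R^k$, let
\[
d(x\,\|\,x')=\sup_{\varphi_1,\dots,\varphi_N}\E\Big|\frac1N\sum_{i=1}^N\big(\varphi_i(x_i)-\E\varphi_i(x'_i)\big)\Big|,
\]
where the $\varphi_i$ range over $1$-Lipschitz functions.
\end{definition}

The test functions may depend on $i$. Thus $d$ controls empirical averages, and it also dominates the average Wasserstein-1 distance between the laws of $x_i$ and $x_i'$.

\paragraph{First order methods.}
The state evolution splits certain deterministic matrices $R$ into a part $L$, treated exactly, and a part $\Psi$, whose output is replaced by a Gaussian vector. We use two splitting rules.
\begin{itemize}
\item The \emph{diagonal rule} takes $\Psi=\off(R)$, the off-diagonal part of $R$, and $L=R-\Psi$.
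\item The \emph{threshold rule} with parameters $\varepsilon,\varepsilon'>0$ takes $L=R_{>\varepsilon}$ and $\Psi=R-\clip(R_{>\varepsilon'})$. Here $R_{>\varepsilon}$ retains the entries of absolute value above $\varepsilon$, and $\clip$ lowers to $\|R\|_\op$ every singular value exceeding $\|R\|_\op$.
\end{itemize}

\begin{definition}[State Evolution]\label{def:se}
For $t=1,\dots,T$, define random vectors $U^t,H^t,G^t,Z^t\in\R^N$ as follows.
\begin{enumerate}
\item Put $U^t_i=f_{t,i}(Z^1_i,\dots,Z^{t-1}_i;a_i)$, regarded as a function of $(G^1,\dots,G^{t-1};a)$. Put
\[
D_{ts}=\E\,\frac{\partial U^t}{\partial G^s},\qquad H^t=U^t-\E U^t-\sum_{s<t}D_{ts}G^s .
\]
\item Put $R_{tt}=M_t$ and $R_{tr}=M_t\sum_{s=r}^{t-1}D_{ts}\Psi_{sr}$ for $r<t$. Apply the splitting rule to each $R_{tr}$ to get $(L_{tr},\Psi_{tr})$.
\item Adjoin $G^t$ so that $(G^s)_{s\le t}$ is a centered Gaussian vector, independent of $a$, with the same covariance as $(\sum_{r\le s}\Psi_{sr}H^r)_{s\le t}$.
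\item Put $Z^t=M_t\,\E U^t+\sum_{r\le t}L_{tr}H^r+G^t$.
\end{enumerate}
If $U^t$ is not smooth, $(D_{ts})_{s<t}$ denotes any limit point, as $\delta\downarrow0$, of the expected Jacobian evaluated at $G+\delta G'$, where $G'$ is an independent standard Gaussian vector. In all cases, Gaussian integration by parts shows that $H^t$ is uncorrelated with $G^1,\dots,G^{t-1}$.
\end{definition}

\begin{theorem}[State Evolution for Every Matrix]\label{thm:gfom}
Suppose that Assumption~\ref{as:gfom} holds, and write $z_i=(z_i^t)_{t\le T}$ and $Z_i=(Z_i^t)_{t\le T}$.
\begin{enumerate}
\item For every $\delta>0$ there is $\varepsilon_0=\varepsilon_0(\delta,T,p,K)>0$ with the following property. For every $N\ge1/\varepsilon_0$ and all matrices, data laws and nonlinearities, there are thresholds $\varepsilon_{tr}\ge\varepsilon_0$ and $\varepsilon'_{tr}>0$ for which the threshold rule gives
\[
d\big((z,a)\,\|\,(Z,a)\big)\le\delta .
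\]
\item If the matrices $\Psi_{tr}$ produced by the diagonal rule are diffuse, then that rule gives $d((z,a)\,\|\,(Z,a))\to0$.
\end{enumerate}
\end{theorem}

Part 1 assumes nothing about the matrices beyond their norm. Since $\varepsilon_0$ does not depend on $N$, each $Z_i$ is a function of $(G_j,a_j)$ at a bounded number of sites $j$. All other interactions act only through a deterministic mean and a Gaussian field. In part 2, $Z_i$ is a function of $(G_i,a_i)$ alone. Its hypothesis concerns finitely many deterministic matrices, which the recursion itself computes.

\paragraph{RLS with a fixed design.}
For the estimator \eqref{eq:rls}, the recursion can be replaced by fixed point equations. The unknowns are $v\in[0,1/\kappa]^N$, $h\in\R^N$ and $\tau\in(0,\infty)^N$. Put
\[
V=\diag(v),\qquad B=A(I+VA)^{-1},\qquad b_i=B_{ii},\qquad \theta_i=1-v_ib_i .
\]
Let $\sZ\sim\mathcal N(0,1)$ be independent of $\beta$. Define the error $\sE_i$, subgradient $\sS_i$ and residual $\sR_i$ by the scalar problem
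\begin{equation}\label{eq:scalar}
b_i\sE_i+\theta_i\sS_i=h_i+\tau_i\sZ,\qquad \sS_i\in\partial\rho_i(\beta_i+\sE_i),\qquad \sR_i=\sE_i-v_i\sS_i .
\end{equation}
Thus $\beta_i+\sE_i$ is the proximal map of $\theta_i\rho_i/b_i$ applied to $\beta_i+(h_i+\tau_i\sZ)/b_i$. The equations are
\begin{equation}\label{eq:fp}
\E[\sZ\sR_i]=0,\qquad
h_i=-\sum_{j\ne i}B_{ij}\,\E\sR_j,\qquad
\tau_i^2=\sigma^2(B-BVB)_{ii}+\sum_{j\ne i}B_{ij}^2\Var\sR_j .
\end{equation}

\begin{theorem}[Fixed Design and Fixed Signal]\label{thm:rls}
Suppose that Assumption~\ref{as:rls} holds and that $X$ is deterministic with no zero column. Then \eqref{eq:fp} has a solution. Take any solution and put $Q=\diag(\Var\sR_j-\sigma^2v_j)$. If
\begin{equation}\label{eq:cert}
\sum_{i\ne j}\big[B_{ij}^4+(BQB)_{ij}^4\big]=o(N),
\end{equation}
then
\begin{equation}\label{eq:concl}
d\big((\hat\beta-\beta,\hat s,\beta)\,\|\,(\sE,\sS,\beta)\big)\to0,
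\qquad
\frac1N\,\E\Big|\,\|\hat\beta-\beta\|^2-\sum_i\E\sE_i^2\,\Big|\to0 .
\end{equation}
\end{theorem}

When $\beta$ is deterministic, the noise is the only randomness in this theorem. Condition \eqref{eq:cert} is then a single deterministic condition on the matrix and the signal, given the penalty and the noise level.

\paragraph{The universality class.}
Let $\mu\neq\delta_0$ be a compactly supported probability measure on $[0,\infty)$.

\begin{definition}[The Class $\V(\mu)$]
A deterministic matrix $J$ with $N$ columns and $\|J\|_\op=O(1)$ belongs to $\V(\mu)$ if $(J\T J)^k-(\int\lambda^k\,d\mu)\,I$ is diffuse for every $k\ge1$.
\end{definition}

Now let the $\beta_i$ be i.i.d.\ with a fixed law, and let $\rho_i=\rho$ be fixed. Use \eqref{eq:scalar} without the index $i$, with
\[
b=\int\frac{\lambda\,d\mu}{1+v\lambda},\qquad b_2=\int\frac{\lambda^2\,d\mu}{(1+v\lambda)^2},\qquad \theta=1-vb .
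\]
Consider two scalar systems, the second depending on a number $\lambda_0\ge0$:
\begin{align}
\E[\sZ\sR]&=0,& h&=0,& \tau^2&=\sigma^2(b-vb_2)+(b_2-b^2)\,\E\sR^2;\label{eq:U}\\
\E[\sZ\sR]&=0,& h&=\Big(b-\frac{\lambda_0}{1+v\lambda_0}\Big)\E\sR,& \tau^2&=\sigma^2(b-vb_2)+(b_2-b^2)\Var\sR.\label{eq:U0}
\end{align}
Both have solutions (Lemma~\ref{lem:exist}). We say that RLS \emph{has limit} $\nu$ if the empirical law of $(\hat\beta_i-\beta_i,\beta_i)$ converges to $\nu$ in Wasserstein-2 distance, in probability. Let $\mathbf S$ be a diagonal matrix of independent uniform signs, independent of everything else.

\begin{theorem}[Exact Universality Class and the Role of Signs]\label{thm:univ}
Under Assumption~\ref{as:rls}, let $\nu$ be the law of $(\sE,\beta_1)$ at a solution of \eqref{eq:U}.
\begin{enumerate}
\item If $J\in\V(\mu)$ and $X=J\mathbf S$, then RLS has limit $\nu$.
\item Conversely, suppose that $\|J\|_\op=O(1)$ and that the spectral law of $J\T J$ tends to $\mu$. If the conclusion of part 1 holds for all ridge penalties and all bounded priors, then $J\in\V(\mu)$.
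\item If $\E\sE=0$ under $\nu$, then RLS has limit $\nu$ for $X=J$, without signs, for every $J\in\V(\mu)$.
\item If $X=J\in\V(\mu)$ and $\|(J\T J-\lambda_0I)\mathbf 1\|^2=o(N)$, then the limit is the law of $(\sE,\beta_1)$ at a solution of \eqref{eq:U0}. Such $J$ exist for every $\lambda_0\ge0$. If $\rho$ is differentiable on $\R$ and $\E\sE\ne0$ under $\nu$, this limit differs from $\nu$ for all but at most one $\lambda_0$.
\end{enumerate}
\end{theorem}

The deterministic factors allowed in \cite{DSL} belong to $\V(\mu)$, and so do rotationally invariant matrices with spectral limit $\mu$, almost surely. Hence $\nu$ is the rotationally invariant limit, and it does not depend on the chosen solution of \eqref{eq:U}. Parts 3 and 4 answer the question about the all-ones vector. It is the only obstruction, and what activates it is the mean of the estimation \emph{error}, rather than the mean of the signal.

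\paragraph{Organization:} Section~\ref{sec:ex} gives examples and Section~\ref{sec:rel} discusses earlier work. Section~\ref{sec:main} derives the three theorems from a state evolution for message passing, which is proved in Section~\ref{sec:vamp}. The appendices prove the supporting lemmas.

\paragraph{Notations:} For matrices, $\|\cdot\|_F$ is the Frobenius norm, $\|\cdot\|_*$ the trace norm, $\|\cdot\|_4$ the \emph{entrywise} $\ell_4$ norm, and $\circ$ the entrywise product. Constants $C,c>0$ do not depend on $N$. We use the elementary bounds
\begin{equation}\label{eq:elem}
\|B\|_4^4\le\|B\|_\op^2\|B\|_F^2\le CN\|B\|_\op^4,\qquad
\|B\circ B'\|_F\le\|B\|_4\|B'\|_4,\qquad
\|B\circ B\|_\op\le\|B\|_\op^2 .
\end{equation}
By H\"older's inequality, the sum of $|B_{ij}|$ over any $O(N)$ positions is at most $CN^{3/4}\|B\|_4$. Diffuse matrices are closed under sums, transposes and multiplication by sparse matrices.

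Let $\xi,\xi'$ be independent standard Gaussian vectors, and put $\xi_r=r\xi+\sqrt{1-r^2}\,\xi'$. We use the standard Gaussian covariance identity and Poincar\'e inequalities:
\begin{equation}\label{eq:gauss}
\Cov(f(\xi),f'(\xi))=\int_0^1\E\langle\nabla f(\xi),\nabla f'(\xi_r)\rangle\,dr,\qquad
\E|f-\E f|^q\le C\,\E\|\nabla f\|^q\quad(q=2,4).
\end{equation}
Here $f,f'$ are Lipschitz functions, and one can take $C=1$ when $q=2$.

\section{Examples}\label{sec:ex}

\subsection{Tight Frames and Kronecker Products}
Suppose that $J\T J$ is a projection of rank $(\alpha+o(1))N$, with $\alpha>0$. Then $J\in\V(\mathrm{Bern}(\alpha))$ exactly when $J\T J-\alpha I$ is diffuse. This includes all equal-norm tight frames whose coherence tends to zero.

The Kronecker product of two matrices in classes $\V(\cdot)$, both of growing size, is again in such a class. This follows by expanding $(mI+\Psi)\otimes(m'I+\Psi')$. Such products typically have off-diagonal Gram entries of order at least $N^{-1/4}$, which the condition of \cite{DSL} excludes.

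\subsection{Partial Cosine and Hadamard Transforms without Signs}
Keep a random fraction of the rows of the discrete cosine or Hadamard matrix. The result lies in the class above, by \cite[Lemma 3]{DSL}. The vector $\mathbf 1$ is an eigenvector, with $\lambda_0=1$ if the constant row is kept and $\lambda_0=0$ otherwise. Theorem~\ref{thm:univ} gives the limit in each case.

If $\rho$ is differentiable and $\nu$ has nonzero mean error, these two limits differ, so a single row changes the answer. Indeed, \eqref{eq:U0} gives $\E\sS=-\lambda_0\E\sE$. Equal limits would therefore force $\E\sS=\E\sE=0$, which would give a solution of \eqref{eq:U} with mean error zero.

\subsection{Signals That Depend on the Design}
Let $A=O\T\Lambda O$, where $O$ is Haar distributed and $\Lambda\succeq0$ is bounded and diagonal. With high probability, \eqref{eq:cert} holds \emph{simultaneously} for all diagonal $V\succeq0$ and $Q$ with entries bounded by a given constant. Solutions of \eqref{eq:fp} obey such a bound, by Lemma~\ref{lem:exist}. Hence Theorem~\ref{thm:rls} applies conditionally on $X$ to every signal satisfying Assumption~\ref{as:rls}, even one chosen after seeing $X$.

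To verify the claim, round the entries of $V$ and $Q$ to a grid of mesh $\delta$. By \eqref{eq:elem}, this changes $\|\off B\|_4$ and $\|\off(BQB)\|_4$ by at most $C\delta N^{1/4}$. It leaves $e^{O(N)}$ choices. Fix one, and partition $[N]$ according to the value of $(v_j,Q_{jj})$.

In either matrix, the part of row $i$ indexed by one class, with $i$ removed, is rotationally invariant and has bounded norm. Classes of size at least $\sqrt N$ therefore contribute $O(\sqrt N)$ to the expectation of the sum in \eqref{eq:cert}. So do the $O(\sqrt N)$ remaining columns. Both $\ell_4$ norms are $O(1)$-Lipschitz in $O$ for the Frobenius norm. By concentration on $SO(N)$ \cite{Ledoux}, a deviation of $\delta N^{1/4}$ has probability at most $2e^{-c\delta^2N^{3/2}}$. A union bound finishes the argument.

\subsection{Coherent Designs}
Convolutions, sparse matrices and designs with strongly correlated columns may violate \eqref{eq:cert}. Theorem~\ref{thm:gfom} still applies to them. Run proximal gradient descent with step $1/K$, starting from the minimizer of the penalty. It contracts by the factor $(1+\kappa/K)^{-1}$, and its initial mean squared distance from $\hat\beta$ is $O(N)$. Realizing $X\T\epsilon$ as $\sigma A^{1/2}w$, with $w$ standard Gaussian, makes this algorithm a GFOM. So the threshold rule describes RLS to any fixed accuracy for every deterministic design satisfying Assumption~\ref{as:rls}.

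\section{Related Work}\label{sec:rel}

\paragraph{Random Matrices.} State evolution was proved for Gaussian matrices in \cite{BM11} and applied to a convex estimator in \cite{BM12}. Correlated Gaussian designs are treated in \cite{CMWei23}, and rotationally invariant ones in \cite{MP17,RSF19,GAK20,Fan22}. Bao, Han and Xu \cite{BHX} and Han \cite{Han} obtain site-dependent state evolutions for matrices with independent entries. All these results average over the matrix.

\paragraph{Structured Matrices.} The closest work is that of Dudeja, Sen and Lu \cite{DSL}, together with \cite{DLS}. Wang, Zhong and Fan \cite{WZF} treat sign and permutation invariant ensembles. Gorini, Jones, Kunisky and Pesenti \cite{GJKP} use diagrammatic expansions to treat fully deterministic matrices, including variants of the Hadamard, sine and cosine transforms. Fan, Misiakiewicz, Wang and Wen \cite{FMWW} apply dynamical universality to spin systems. They allow deterministic delocalized couplings at zero external field and use random signs otherwise.

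These results rely on quantitative delocalization or on limits of diagram sums. Part 1 of Theorem~\ref{thm:gfom} needs neither, and it covers matrices that imitate no ensemble. We take the reduction of a GFOM to a divergence-free iteration from \cite{CMWu20,DSL}, and the algorithmic approach to convex estimators from \cite{BM12,GAK20}.

\paragraph{Fixed Designs.} Lei, Bickel and El Karoui \cite{LBE} prove coordinatewise asymptotic normality of unpenalized M-estimators for fixed designs, using a second-order Poincar\'e inequality. Equations with site-dependent parameters go back to the adaptive TAP method of Opper and Winther \cite{OW}. Versions that also track variances over the data were derived by the replica method in \cite{MO,TK}. The system \eqref{eq:fp} is of this type. Theorem~\ref{thm:rls} supplies a proof and a condition for its validity.

\paragraph{Probabilistic Tools.} Our Gaussian approximation is a second-order Poincar\'e argument in the sense of \cite{Chatterjee,NPR}. Lemma~\ref{lem:word} is a form of asymptotic freeness over the diagonal; compare \cite{AF,ACDGM}. Here the random diagonal matrices may depend on each other and on the deterministic matrices. The decomposition into a local part and a Gaussian part is reminiscent of regularity lemmas for low-degree polynomials \cite{DS}.

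\section{Proofs of Theorems~\ref{thm:gfom}--\ref{thm:univ}}\label{sec:main}

\paragraph{Roadmap.} We first state a state evolution for message passing with diffuse matrices and local nonlinearities. We then show that every GFOM is close to such an iteration. Finally, we construct a stationary iteration of this kind that converges to the RLS estimator, and specialize it to $\V(\mu)$.

\subsection{Vector Approximate Message Passing}

\begin{definition}[Local Maps]\label{def:local}
A map $F=(F_i)_{i\le N}$ of $(g;a)\in\R^{N\times t}\times\R^{N\times p}$ is \emph{local} if each $F_i$ depends only on the rows in a set $\mathcal N(i)$ of size $O(1)$, and each row lies in $O(1)$ of these sets. We also require, uniformly in $i$ and $N$, that $F_i$ be Lipschitz in $g$ with a constant independent of $a$, that it be Lipschitz in all its arguments on bounded sets, and that $|F_i(0;a)|\le C(1+\|a_{\mathcal N(i)}\|)$.
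\end{definition}

A \emph{vector approximate message passing} (VAMP) iteration has the form
\begin{equation}\label{eq:vamp}
\eta^t=F_t(g^1,\dots,g^{t-1};a),\qquad g^t=\sum_{r\le t}\Psi_{tr}\eta^r .
\end{equation}
Its state evolution is $H^t=F_t(G^1,\dots,G^{t-1};a)$, with $G$ defined as in step 3 of Definition~\ref{def:se}. We write $\eta,g,H,G\in\R^{TN}$ for the stacked vectors.

If the $\Psi_{tr}$ are bounded, the $F_t$ are local, and the $a_i$ are independent with bounded second moments, then $\Cov H$ and $\Cov G$ are bounded. This follows by induction on $t$. For a unit vector $x$, the Poincar\'e inequality bounds $\Var(\langle x,H^t\rangle\mid a)$, and local dependence bounds the variance of $\E[\langle x,H^t\rangle\mid a]$.

\begin{theorem}\label{thm:vamp}
Let the $a_i$ be independent with uniformly bounded fourth moments, the $F_t$ local, and the $\Psi_{tr}$ diffuse. Assume that the iteration is \emph{asymptotically divergence-free}: for each $t$, the $L^2$ projections of $H^t_1,\dots,H^t_N$ onto the affine functions of $(G^s)_{s<t}$ have total squared norm $o(N)$. Then:
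\begin{enumerate}
\item[(a)] For all local maps $\varphi,\psi$ and all deterministic $m$ with $\|m\|^2=O(N)$,
\[
\E\big|\langle\varphi(g;a),m+\psi(g;a)\rangle-\E\langle\varphi(G;a),m+\psi(G;a)\rangle\big|=o(N).
\]
\item[(b)] $\|\E\eta\eta\T-\Cov H\|_*=o(N)$.
\item[(c)] $\Tr(B\Cov H)=o(N)$ for every diffuse $B$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:gfom}: General First Order Methods}

\begin{proposition}\label{prop:split}
Under Assumption~\ref{as:gfom}, run Definition~\ref{def:se} with any sparse $L_{tr}$ and diffuse $\Psi_{tr}$. Put $\Xi_{tr}=R_{tr}-L_{tr}-\Psi_{tr}$. Then
\[
\limsup_N d\big((z,a)\,\|\,(Z,a)\big)\le C_0\sum_{r\le t\le T}\limsup_N\big(N^{-1}\E\|\Xi_{tr}H^r\|^2\big)^{1/2},
\]
where $C_0$ depends only on $T$ and $K$.
\end{proposition}

\begin{proof}
Absorb $\E a_i$ into $f_{t,i}$. By induction, $Z^t$ and $U^t$ are jointly Lipschitz functions of $(G;a)$ with the bounded dependence structure of Definition~\ref{def:local}. The matrices $D_{ts}$ are sparse and the $R_{tr}$ are bounded. Write $H^t=F_t(G^1,\dots,G^{t-1};a)$. Since $\E H^t=0$ and the arguments have bounded second moments, $F_{t,i}(0;0)=O(1)$. Thus $F_t$ is local, and it is exactly divergence-free.

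Run \eqref{eq:vamp} with these maps, and put
\[
\tilde z^t=M_t\E U^t+\sum_{r\le t}L_{tr}\eta^r+g^t .
\]
This is the function that defines $Z^t$, evaluated at $g$ instead of $G$. After subtracting constants, any $1$-Lipschitz test functions of $(\tilde z_i,a_i)$ form a local map. So Theorem~\ref{thm:vamp}(a) gives $d((\tilde z,a)\,\|\,(Z,a))\to0$.

By the definition of $F_t$,
\[
f_t(\tilde z^1,\dots,\tilde z^{t-1};a)=\E U^t+\sum_{s<t}D_{ts}g^s+\eta^t .
\]
Multiplying by $M_t$ gives
\[
M_tf_t(\tilde z^1,\dots,\tilde z^{t-1};a)=M_t\E U^t+\sum_{r\le t}R_{tr}\eta^r=\tilde z^t+\sum_{r\le t}\Xi_{tr}\eta^r .
\]
Hence $\tilde z$ solves \eqref{eq:gfom} up to additive errors, and $\|z-\tilde z\|\le C_0\sum_{r\le t}\|\Xi_{tr}\eta^r\|$. This step uses only the Lipschitz constants of the original iteration. Finally, $\E\|\Xi_{tr}\eta^r\|^2=\E\|\Xi_{tr}H^r\|^2+o(N)$ by Theorem~\ref{thm:vamp}(b).
\end{proof}

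The next lemma, proved in Appendix~\ref{app:split}, shows that every bounded matrix has a good splitting.

\begin{lemma}\label{lem:split}
Let $R$ be bounded. Along a subsequence there are numbers $\varepsilon'_N>0$ such that $\Psi=R-\clip(R_{>\varepsilon_N'})$ is diffuse and
\[
\lim_{k\to\infty}\limsup_N N^{-1}\|R-R_{>1/k}-\Psi\|_F^2=0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gfom}]
Part 2 is Proposition~\ref{prop:split} with $\Xi_{tr}=0$.

Suppose that part 1 fails for some $\delta$. Then for each $n$ there is an instance of size $N\ge n$ for which no thresholds with $\varepsilon_{tr}\ge1/n$ work. We construct thresholds along a subsequence, by induction on $t$.

Once the earlier thresholds are fixed, $R_{tr}$ and $\Cov H^r$ are determined and bounded for all $r\le t$. Apply Lemma~\ref{lem:split} to each $R_{tr}$, passing to further subsequences. Since
\[
\E\|\Xi_{tr}H^r\|^2\le\|\Cov H^r\|_\op\|\Xi_{tr}\|_F^2,
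\]
we can choose a constant $\varepsilon_{tr}>0$ that makes the corresponding summand in Proposition~\ref{prop:split} smaller than $\delta/(2C_0T^2)$. The matrix $(R_{tr})_{>\varepsilon_{tr}}$ is sparse, because each row and column has at most $\|R_{tr}\|_\op^2/\varepsilon_{tr}^2$ nonzero entries.

The proposition now gives $\limsup d\le\delta/2$ along the final subsequence. Eventually every $\varepsilon_{tr}$ exceeds $1/n$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rls}: RLS Estimators}

We begin with some algebra. The matrix $B$ is symmetric, $0\preceq B\preceq A$, and
\begin{equation}\label{eq:B}
(I+AV)B=A,\qquad B-BVB=(I+AV)^{-1}A(I+VA)^{-1}\succeq0 .
\end{equation}
With $Y=V^{1/2}AV^{1/2}$ and $\theta_0=\kappa/(\kappa+K)$, we also have
\begin{equation}\label{eq:theta}
V^{1/2}BV^{1/2}=Y(I+Y)^{-1}\preceq(1-\theta_0)I .
\end{equation}
In particular, $\theta_i\ge\theta_0$.

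Regard the solution of \eqref{eq:scalar} as a function of its right side and of $\beta_i$. Strong convexity shows that it is unique and uniformly Lipschitz. Primes will denote derivatives with respect to the right side. They satisfy
\[
\sS_i'=1-b_i\sR_i',\qquad \sE_i'=v_i+\theta_i\sR_i',\qquad \sS_i'\ge\kappa\sE_i'\ge0 .
\]
Put $w_i=\E(\sR_i')^2$ and $\omega_i=b_i\theta_i+\kappa\theta_0^2$. If $\tau_i>0$ and $\E[\sZ\sR_i]=0$, then $\E\sR_i'=0$. Taking expectations in $\sE_i'\sS_i'\ge\kappa(\sE_i')^2$ gives $v_i-b_i\theta_iw_i\ge\kappa\theta_i^2w_i$. Therefore
\begin{equation}\label{eq:stab}
\omega_iw_i\le v_i,\qquad b_i\theta_i\le(1-c_0)\omega_i,\qquad c_0=\frac{\kappa\theta_0^2}{K+\kappa\theta_0^2}.
\end{equation}

The following lemma is proved in Appendix~\ref{app:exist}.

\begin{lemma}\label{lem:exist}
If Assumption~\ref{as:rls} holds and $X$ has no zero column, then \eqref{eq:fp} has a solution. Every solution satisfies $\max_i(\tau_i^2+\Var\sR_i)\le C$ and $\sum_i\E\sE_i^2\le CN$. The systems \eqref{eq:U} and \eqref{eq:U0} also have solutions.
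\end{lemma}

We prove the convergence statement for approximate solutions, so that it also yields Theorem~\ref{thm:univ}.

\begin{proposition}\label{prop:rls}
Suppose that Assumption~\ref{as:rls} holds with $X$ deterministic. Take $v_i\in[0,1/\kappa]$, $b_i\in[0,K]$, $h_i\in\R$ and $\tau_i\in(0,C]$, with $\theta_i=1-v_ib_i\ge\theta_0$. Here $b_i$ need not equal $B_{ii}$. Define the scalar variables by \eqref{eq:scalar}, and put $x_i=\Var\sR_i$ and $\Psi=B-\diag(b)$. Assume that:
\begin{enumerate}
\item[(i)] $\E[\sZ\sR_i]=0$ for all $i$, and $\sum_i\E\sE_i^2=O(N)$;
\item[(ii)] $\Psi$ and $\sigma^2(B-BVB)+\Psi\diag(x)\Psi-\diag(\tau^2)$ are diffuse;
\item[(iii)] $\|h+\Psi\,\E\sR\|^2=o(N)$.
\end{enumerate}
Then \eqref{eq:concl} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: A VAMP iteration.} Choose an orthogonal matrix $O$ such that $\Psi_0=\sigma(B-BVB)^{1/2}O$ is diffuse. One exists, since $\E\|\Psi_0\|_4^4=O(1)$ when $O$ is Haar distributed. Let $\xi,\xi'$ be independent standard Gaussian vectors, independent of $\beta$, and put $n=\Psi_0\xi$. By \eqref{eq:B}, we may realize $X\T\epsilon$ as $(I+AV)n$.

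Let $F_i(g;\beta_i)$ be $\sR_i-\E\sR_i$, with the right side of \eqref{eq:scalar} replaced by $h_i+g$ in the first term. Define
\[
\zeta^0_i=\sqrt{x_i}\,\xi_i',\qquad g^k=n-\Psi\zeta^{k-1},\qquad \zeta_i^k=F_i(g_i^k;\beta_i),\qquad k\ge1.
\]
After shifting the time index, this is an iteration \eqref{eq:vamp} with data $(\beta_i-\E\beta_i,\xi_i,\xi_i')$. Let $H^k,G^k$ be the state evolution vectors corresponding to $\zeta^k,g^k$.

\emph{Step 2: Stationarity.} We show by induction that the iteration is asymptotically divergence-free and that
\begin{equation}\label{eq:stat}
\|\Cov H^k-\diag(x)\|_F^2=o(N).
\end{equation}
Both claims hold at $k=0$. Since $H^{k-1}$ is independent of $\xi$,
\[
\Cov G^k=\sigma^2(B-BVB)+\Psi\Cov(H^{k-1})\Psi .
\]
By (ii) and the induction hypothesis, $\Cov G^k-\diag(\tau^2)$ is diffuse. Rescale each $G_i^k$ to a Gaussian $\bar G_i^k$ of variance $\tau_i^2$, using an independent Gaussian if $G_i^k=0$. Then $\E\|G^k-\bar G^k\|^2=o(N)$.

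By (i), $F_i(\bar G_i^k;\beta_i)$ is orthogonal to $1$ and $\bar G_i^k$, and hence to all affine functions of $G$. This proves the divergence-free property at step $k$. It also proves \eqref{eq:stat} for the diagonal entries.

For $i\ne j$, independence of the $\beta_i$ and \eqref{eq:gauss} give $|\Cov(H_i^k,H_j^k)|\le C|\Cov(G_i^k,G_j^k)|$. Hence $\off(\Cov H^k)$ is diffuse. Applying Theorem~\ref{thm:vamp}(c) to this matrix shows that its squared Frobenius norm is $o(N)$. This completes the induction.

\emph{Step 3: Contraction.} Write $\Delta^k=H^k-H^{k-1}$. The vector $G^{k+1}-G^k$ has covariance $\Psi\Cov(\Delta^k)\Psi$. Substituting $B=\Psi+\diag(b)$ into $BVB\preceq B$ gives
\[
\Psi V\Psi\preceq\diag(b\theta)+\big(\Psi-\diag(b)V\Psi-\Psi V\diag(b)\big).
\]
The matrix in parentheses is diffuse. So Theorem~\ref{thm:vamp}(c) gives
\begin{equation}\label{eq:energy}
\sum_iv_i\E(G_i^{k+1}-G_i^k)^2\le\sum_ib_i\theta_i\E(\Delta_i^k)^2+o(N).
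\end{equation}
The Gaussians $\bar G_i^{k+1}$ and $\bar G_i^k$ have equal variances. Expand $F_i$ in Hermite polynomials, conditionally on $\beta_i$, and use $1-r^j\le j(1-r)$ for $|r|\le1$. This gives
\[
\E\big(F_i(\bar G_i^{k+1};\beta_i)-F_i(\bar G_i^k;\beta_i)\big)^2\le w_i\,\E(\bar G_i^{k+1}-\bar G_i^k)^2 .
\]
Together with \eqref{eq:stab} and \eqref{eq:energy}, this yields
\[
\sum_i\omega_i\E(\Delta_i^{k+1})^2\le(1-c_0)\sum_i\omega_i\E(\Delta_i^k)^2+o(N).
\]
The weights $\omega_i$ are bounded above and away from zero. By Theorem~\ref{thm:vamp}(b),
\begin{equation}\label{eq:cauchy}
\limsup_N N^{-1}\E\|\zeta^k-\zeta^{k-1}\|^2\le C(1-c_0)^k .
\end{equation}

\emph{Step 4: Comparison with the estimator.} Let $(e^k,s^k)$ solve the scalar problems with right side $h+g^k$. Put $r^k=e^k-Vs^k=\E\sR+\zeta^k$. Then $s^k+\diag(b)r^k=h+g^k$, and so
\[
s^k+Br^k-n=\Psi(\zeta^k-\zeta^{k-1})+h+\Psi\,\E\sR .
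\]
Multiply by $I+AV$. By \eqref{eq:B}, the left side becomes $s^k+Ae^k-X\T\epsilon$. This is a subgradient of the objective \eqref{eq:rls} at $\beta+e^k$. Strong convexity, (iii) and \eqref{eq:cauchy} now give
\[
\limsup_N N^{-1}\E\big[\|\hat\beta-\beta-e^k\|^2+\|\hat s-s^k\|^2\big]\le C(1-c_0)^k .
\]

The vectors $e^k-\E\sE$ and $s^k-\E\sS$ are local functions of $g^k$ and the data. Apply Theorem~\ref{thm:vamp}(a), and replace $G^k$ by $\bar G^k$. This gives \eqref{eq:concl} with $(e^k,s^k)$ in place of $(\hat\beta-\beta,\hat s)$. For the squared norm, use $\varphi=\psi=e^k-\E\sE$ and $m=2\E\sE$. Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rls}]
Lemma~\ref{lem:exist} and \eqref{eq:fp} give (i), (iii) and the bound on $\tau$. The matrix $\Psi=\off B$ is diffuse by \eqref{eq:cert}. The second matrix in (ii) has zero diagonal, by \eqref{eq:fp}. Its off-diagonal part differs from $\off(BQB)$ by products of $\Psi$ with bounded diagonal matrices. So (ii) holds as well.
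\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}: Universality}

Put $A=J\T J$, and enlarge $K$ if necessary so that $\lambda_0\le K$. If $J\in\V(\mu)$, polynomial approximation and \eqref{eq:elem} show that $f(A)-(\int f\,d\mu)I$ is diffuse for every continuous $f$. Hence, for constants $v$ and $x$, condition (ii) of Proposition~\ref{prop:rls} holds with $b_i=b$ and
\[
\tau_i^2=\sigma^2(b-vb_2)+(b_2-b^2)x .
\]

\paragraph{Part 1.} Write $\varsigma_i$ for the signs. Changing variables by $\mathbf S$ gives a problem with design $J$, signal $\varsigma_i\beta_i$ and penalties $\rho(\varsigma_i\,\cdot)$. Take $h=0$. The new scalar solution at right side $g$ is $\varsigma_i$ times the original solution at $\varsigma_ig$. Its residual has mean zero and variance $\E\sR^2$, and is orthogonal to $\sZ$. Thus \eqref{eq:U} gives (i)--(iii).

The proof of Proposition~\ref{prop:rls} applies with $\varsigma_i$ included in the data. All scalar inequalities hold conditionally on the sign. The nonlinearities, and the test functions of the original coordinates, become local maps once they are interpolated linearly in $\varsigma_i\in[-1,1]$ and held constant outside. Convergence for Lipschitz tests, together with convergence of second moments, gives Wasserstein-2 convergence.

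\paragraph{Part 2.} Take a bounded symmetric prior with fourth cumulant $\kappa_4>0$, and $\rho(x)=\kappa x^2/2$. The scalar problem is linear. So for some constant $c$, the variable $\sE+c\beta_1$ is a centered Gaussian, with variance $s^2$ say.

Given $\mathbf S$, the vector $q=\hat\beta-\beta+c\beta$ equals $\mathbf SW\mathbf S\beta$ plus an independent centered Gaussian vector, where $W=cI-\kappa(A+\kappa I)^{-1}$. The conditional variance of $q_i$ does not depend on $\mathbf S$. Therefore
\[
\E q_i^4=3(\E q_i^2)^2+\kappa_4\sum_jW_{ij}^4 .
\]
All moments of $q_i$ are uniformly bounded. The assumed convergence thus gives $N^{-1}\sum_i\E q_i^2\to s^2$ and $N^{-1}\sum_i\E q_i^4\to3s^4$. Jensen's inequality forces $\|W\|_4^4=o(N)$.

Taking traces identifies the constant: $f(A)-(\int f\,d\mu)I$ is diffuse for $f(\lambda)=(\lambda+\kappa)^{-1}$ and every $\kappa>0$. The closed span of these functions in $C[0,K]$ contains all their derivatives in $\kappa$. By the Stone--Weierstrass theorem, it is the whole space. Hence $J\in\V(\mu)$.

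\paragraph{Part 3.} When $h=0$, we have $\E\sE=\theta\,\E\sR$. So $\E\sR=0$ and $\Var\sR=\E\sR^2$. Proposition~\ref{prop:rls} then applies directly to $X=J$.

\paragraph{Part 4.} Put $b_0=\lambda_0/(1+v\lambda_0)$. The spectral theorem gives $\|(B-b_0I)\mathbf 1\|^2=o(N)$. Hence a solution of \eqref{eq:U0} satisfies (i)--(iii), and Proposition~\ref{prop:rls} gives the limit.

To construct such a design, start from any member of $\V(\mu)$. Replace $A$ by $\Pi A\Pi+\lambda_0(I-\Pi)$, where $\Pi=I-\mathbf 1\mathbf 1\T/N$, and take its square root. Each power of $A$ changes by a bounded matrix of bounded rank, which is diffuse.

Finally, \eqref{eq:U} gives $\E\sS=-(b/\theta)\E\sE$, while \eqref{eq:U0} gives $\E\sS=-\lambda_0\E\sE$. If $\rho$ is differentiable, the law of $(\sE,\beta_1)$ determines $\E\sS$. When $\E\sE\neq0$, the limits can therefore agree only if $\lambda_0$ equals the value $b/\theta$ from \eqref{eq:U}. \qed

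\section{Proof of the State Evolution for VAMP}\label{sec:vamp}

\subsection{Key Intermediate Results}

The Jacobian of a VAMP iteration is a sum of alternating products of diffuse matrices and random sparse matrices. The divergence-free condition centers the random factors. The main observation is that centering alone keeps these products diffuse, however the factors depend on each other.

Let $\xi$ be a standard Gaussian vector of any dimension. Call a random matrix $P(\xi)$ \emph{tame} if it is supported on a deterministic pattern with $O(1)$ entries in each row and column, its entries are $O(1)$, and $\xi\mapsto P(\xi)$ is $O(1)$-Lipschitz for the Frobenius norm.

\begin{lemma}[Alternating Products]\label{lem:word}
Let $B_1,\dots,B_m$ be diffuse, and let $P_1(\xi),\dots,P_{m-1}(\xi)$ be tame with $\E P_j=0$. Then
\[
\E\|B_1P_1B_2\cdots P_{m-1}B_m\|_4^4=o(N).
\]
\end{lemma}

This controls the first two derivatives of a smooth iteration, and gives the following result. Greek indices range over the $TN$ stacked coordinates.

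\begin{lemma}[Smooth Iterations]\label{lem:smooth}
Run \eqref{eq:vamp} with diffuse $\Psi_{tr}$ and data $a=\xi\sim\mathcal N(0,I_N)$. Suppose that the $F_t$ are local, with uniformly bounded derivatives of orders one to three. Suppose also that $\E\eta=0$ and $\E\,\partial_gF(g;\xi)=0$, under the actual law of the iterates. Let $G\sim\mathcal N(0,\Cov g)$ be independent of $\xi$.
\begin{enumerate}
\item There are numbers $\varepsilon_\alpha\ge0$ with $\sum_\alpha\varepsilon_\alpha^2=o(N)$ such that
\[
|\E\varphi(g_I,\xi_{I'})-\E\varphi(G_I,\xi_{I'})|\le C'\sum_{\alpha\in I}\varepsilon_\alpha
\]
whenever $|I|+|I'|\le C$ and $\varphi$ has a locally Lipschitz gradient with $\|\nabla^2\varphi(x)\|\le C(1+\|x\|)$.
\item $\Tr(B\Cov\eta)=o(N)$ for every diffuse $B$.
\item $\|\Cov\eta-\Cov F(G;\xi)\|_F^2=o(N)$.
\end{enumerate}
\end{lemma}

The last ingredient replaces general data by smooth functions of Gaussians.

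\begin{lemma}[Smoothing]\label{lem:approx}
Let $a$ be as in Theorem~\ref{thm:vamp}. Fix finitely many local maps and $\delta\in(0,1)$. On an enlarged probability space there are standard Gaussians $\xi_i$, with the pairs $(a_i,\xi_i)$ independent across $i$, such that each of the maps $F$ has a local approximation $\Phi(g;\xi)$ with the following properties. The functions $\Phi_i$ and their derivatives up to order three are bounded by a constant depending on $\delta$. For every random array $g'$,
\[
N^{-1}\E\|\Phi(g';\xi)-F(g';a)\|^2\le C\delta^2+C\,\mathcal T(g'),\qquad
\mathcal T(g')=\frac1N\sum_\alpha\E(|g_\alpha'|-1/\delta)_+^2,
\]
where $C$ does not depend on $\delta$.
\end{lemma}

These three lemmas are proved in Appendix~\ref{app:gauss}.

\subsection{Proof of Theorem~\ref{thm:vamp}}

Apply Lemma~\ref{lem:approx} to $F_1,\dots,F_T,\varphi,\psi$, and let $\Phi_t$ approximate $F_t$. Define a smooth iteration $(\tilde\eta,\tilde g)$ with the same matrices $\Psi_{tr}$ and with nonlinearities
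\[
\tilde F_t(g;\xi)=\Phi_t(g;\xi)-m_t-D_tg,\qquad m_t=\E\Phi_t(\tilde g;\xi),\qquad D_t=\E\,\partial_g\Phi_t(\tilde g;\xi).
\]
Only blocks before time $t$ enter these formulas, so the definition is recursive. Each $D_t$ is sparse and each $\tilde g^t$ is centered. For fixed $\delta$, this iteration satisfies the hypotheses of Lemma~\ref{lem:smooth}.

For random vectors, write $x\approx x'$ if $\lim_{\delta\to0}\limsup_NN^{-1}\E\|x-x'\|^2=0$. For matrices, use the same symbol with $N^{-1}\|\cdot\|_*$ in place of the mean square. If $x\approx x'$ and $\E\|x'\|^2=O(N)$, the Cauchy--Schwarz inequality shows that their covariance matrices, and their second moment matrices, are also related by $\approx$. We prove by induction that
\begin{equation}\label{eq:ind}
\tilde\eta^{\le t}\approx\eta^{\le t},\qquad \Cov\tilde\eta^{\le t}\approx\Cov H^{\le t}.
\end{equation}

\paragraph{Step 1: Coupling.} Assume \eqref{eq:ind} at time $t-1$, and restrict all fields to their first $t-1$ blocks. Then $\tilde g\approx g$ and $\Cov\tilde g\approx\Cov G$. We use the Powers--St\o rmer inequality \cite{PS}, which states that $\|\Sigma^{1/2}-\Sigma'^{1/2}\|_F^2\le\|\Sigma-\Sigma'\|_*$ for $\Sigma,\Sigma'\succeq0$. It gives a jointly Gaussian coupling $\tilde G\approx G$, independent of $(a,\xi)$, with $\Cov\tilde G=\Cov\tilde g$.

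The coordinates of $G$ have bounded variance, so $\mathcal T(G)$ vanishes in the iterated limit. The same then holds for $\mathcal T(\tilde G)$ and, by Lemma~\ref{lem:smooth}(1), for $\mathcal T(\tilde g)$. Lemma~\ref{lem:approx} and the Lipschitz property of $F_s$ give
\begin{equation}\label{eq:close}
\Phi_s(\tilde g;\xi)\approx F_s(g;a)=\eta^s,\qquad \Phi_s(\tilde G;\xi)\approx F_s(G;a)=H^s,\qquad s\le t.
\end{equation}

\paragraph{Step 2: The corrections are negligible.} Put $\hat m_s=\E\Phi_s(\tilde G;\xi)$ and $\hat D_s=\E\,\partial_g\Phi_s(\tilde G;\xi)$. By Gaussian integration by parts, $\hat m_s+\hat D_s\tilde G$ is the projection of $\Phi_s(\tilde G;\xi)$ onto the affine functions of $(\tilde G,G)$. The projection of $H^s$ onto that space equals its projection onto the affine functions of $(G^r)_{r<s}$. That projection is negligible by hypothesis. So \eqref{eq:close} gives $\hat m_s+\hat D_s\tilde G\approx0$.

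For fixed $\delta$, the matrix $\Cov\tilde G$ is bounded, and Lemma~\ref{lem:smooth}(1) gives $\|m_s-\hat m_s\|^2+\|D_s-\hat D_s\|_F^2=o(N)$. Hence $m_s+D_s\tilde G\approx0$. Since $\tilde g$ and $\tilde G$ have the same mean and covariance, also $m_s+D_s\tilde g\approx0$.

Thus $\tilde\eta^s\approx\eta^s$ and $\tilde F_s(\tilde G;\xi)\approx H^s$ for $s\le t$. Lemma~\ref{lem:smooth}(3) now gives \eqref{eq:ind} at time $t$.

\paragraph{Step 3: Conclusion.} Since $\tilde\eta$ is centered, \eqref{eq:ind} proves (b). Together with Lemma~\ref{lem:smooth}(2), it proves (c).

For (a), let $\tilde\varphi,\tilde\psi$ be the smooth approximations of $\varphi,\psi$. Step 1, now with all $T$ blocks, proves the analogue of \eqref{eq:close} for these maps. So it suffices to study
\[
N^{-1}\langle\tilde\varphi(\tilde g;\xi),\,m+\tilde\psi(\tilde g;\xi)\rangle
\]
for fixed $\delta$. This is an $O(N^{-1/2})$-Lipschitz function of $\xi$, so its variance tends to zero. By Lemma~\ref{lem:smooth}(1) and the Cauchy--Schwarz inequality, its mean changes by $o(1)$ when $\tilde g$ is replaced by $\tilde G$. This proves (a). \qed

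\section{Discussion and Future Work}

Over a fixed number of iterations, a bounded matrix acts on independent data in three ways. It transports means, it couples each site to boundedly many others, and it produces a Gaussian field. Spectral universality is the case where the second effect is confined to the diagonal and the first is absent, or is turned into Gaussian noise by random signs.

Several questions are not addressed here. Part 1 of Theorem~\ref{thm:gfom} uses compactness, so it gives no explicit $\varepsilon_0$. All statements keep the number of iterations fixed and control an average over coordinates. Theorems~\ref{thm:rls} and~\ref{thm:univ} require strong convexity and positive noise, whereas the comparison theorem of \cite{DSL} also allows zero noise. It would also be useful to have a version of \eqref{eq:fp}, with a sparse matrix in place of $V$, that applies when \eqref{eq:cert} fails.

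\appendix
\section{Proofs of the Gaussian Lemmas}\label{app:gauss}

\subsection{Proof of Lemma~\ref{lem:word}}

List the allowed positions in each row. This writes a centered tame matrix as a sum of $O(1)$ terms $\diag(d(\xi))\Pi$, where $\Pi$ is deterministic and sparse, and $d$ is centered, $O(1)$-Lipschitz and entrywise bounded. Absorb each $\Pi$ into the next diffuse factor. We may therefore assume that $P_j=\diag(d_j)$.

Let $J_j$ be the Jacobian of $d_j$, so that $\|J_j\|_\op\le C$. Write $W$ for the full product, and put
\[
W_{\le j}=B_1P_1\cdots B_j,\qquad W_{>j}=B_{j+1}P_{j+1}\cdots B_m .
\]
All these matrices have bounded operator norm. We use induction on $m$; the case $m=1$ is the hypothesis.

\emph{Fluctuations.} We have
\begin{equation}\label{eq:gradW}
\nabla W_{ik}=\sum_{j<m}J_j\T\big((W_{\le j})_{il}(W_{>j})_{lk}\big)_l .
\end{equation}
So $\|\nabla W_{ik}\|^2\le C\sum_j[(W_{\le j}\circ W_{\le j})(W_{>j}\circ W_{>j})]_{ik}$. By \eqref{eq:gauss}, \eqref{eq:elem} and the induction hypothesis,
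\[
\E\|W-\E W\|_4^4\le C\sum_{j<m}\E\big\|(W_{\le j}\circ W_{\le j})(W_{>j}\circ W_{>j})\big\|_F^2
\le C\sum_{j<m}\E\|W_{\le j}\|_4^4=o(N).
\]

\emph{Mean.} We have $\E W=B_1\E[P_1W_{>1}]$. Since $d_1$ is centered, the $(i,k)$ entry of $\E[P_1W_{>1}]$ is $\Cov(d_{1,i},(W_{>1})_{ik})$. Put $Y_j=B_2P_2\cdots B_j$. The covariance identity and the analogue of \eqref{eq:gradW} give
\[
\E[P_1W_{>1}]=\sum_{j=2}^{m-1}\int_0^1\E\Big[\Big(\big(J_1(\xi_r)J_j(\xi)\T\big)\circ Y_j\Big)W_{>j}\Big]\,dr .
\]
By \eqref{eq:elem} and the induction hypothesis, each term has Frobenius norm at most $CN^{1/4}\E\|Y_j\|_4=o(\sqrt N)$. Hence $\|\E W\|_4^4\le C\|\E W\|_F^2=o(N)$. \qed

These estimates are uniform over tame matrices with given bounds. We use this below when integrating over $r$.

\subsection{Proof of Lemma~\ref{lem:smooth}}

In stacked notation, $\eta=F(g;\xi)$ and $g=\Psi\eta$. Both are $O(1)$-Lipschitz functions of $\xi$. Put $P=\partial_gF$ and $Q=\partial_\xi F$, evaluated at $(g;\xi)$. They are tame, and $\E P=0$. The matrix $\Psi P$ is strictly block lower triangular, so
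\[
Y=(I-\Psi P)^{-1}\Psi=\sum_{k<T}(\Psi P)^k\Psi .
\]
Lemma~\ref{lem:word} gives $\E\|Y\|_4^4=o(N)$. Put $\varepsilon_\alpha=(\E\max_\gamma Y_{\alpha\gamma}^2)^{1/2}$. Then $\sum_\alpha\varepsilon_\alpha^2=o(N)$.

Let $\mathcal J$ be the Jacobian of $\xi\mapsto(g,\xi)$. Differentiating $g=\Psi F(g;\xi)$ gives
\[
\partial_\xi g=YQ,\qquad \partial_\xi\eta=(I+PY)Q,\qquad
\nabla^2g_\alpha=\mathcal J\T\Big(\sum_\gamma Y_{\alpha\gamma}\nabla^2F_\gamma\Big)\mathcal J .
\]
By locality, the middle matrix in the last formula has $O(1)$ nonzero entries in each row and column, each at most $C\max_\gamma|Y_{\alpha\gamma}|$. Hence
\begin{equation}\label{eq:deriv}
\E\|\nabla^2g_\alpha\|_\op^2+\E\|\nabla g_\alpha\|_\infty^2\le C\varepsilon_\alpha^2 .
\end{equation}

\emph{Part 1.} By mollification, we may assume that $\varphi$ is smooth. Let $x=(g_I,\xi_{I'})$, which is centered. Let $x^0$ be an independent copy of $(G_I,\xi_{I'})$. Put
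\[
\Gamma_{jk}=\int_0^1\langle\nabla x_j(\xi),\nabla x_k(\xi_r)\rangle\,dr ,
\]
so that $\E\Gamma=\Cov x$. Differentiate along $\sqrt s\,x+\sqrt{1-s}\,x^0$ and apply \eqref{eq:gauss}. This gives
\[
\E\varphi(x)-\E\varphi(x^0)=\frac12\int_0^1\E\Tr\big[\nabla^2\varphi(\sqrt s\,x+\sqrt{1-s}\,x^0)\,(\Gamma-\Cov x^0)\big]\,ds .
\]
By the Poincar\'e inequality in $(\xi,\xi')$ and \eqref{eq:deriv}, each entry of $\Gamma-\E\Gamma$ has $L^2$ norm at most $C\sum_{\alpha\in I}\varepsilon_\alpha$. The matrices $\Cov x$ and $\Cov x^0$ differ only in the entries $\Cov(g_\alpha,\xi_j)=\E\,\partial_jg_\alpha$. These obey the same bound, by \eqref{eq:deriv}. The Cauchy--Schwarz inequality finishes the proof.

\emph{Part 2.} Let primes denote evaluation at $\xi_r$. By the covariance identity,
\[
\Tr(B\Cov\eta)=\int_0^1\E\Tr\big[(I+P'Y')\T B(I+PY)\;QQ'^{\mathsf T}\big]\,dr .
\]
The matrix $(I+P'Y')\T B(I+PY)$ is a sum of products covered by Lemma~\ref{lem:word}, with underlying Gaussian vector $(\xi,\xi')$. Its expected $\ell_4$ norm is therefore $o(N^{1/4})$. The matrix $QQ'^{\mathsf T}$ has $O(N)$ nonzero entries, all bounded. By H\"older's inequality, the trace is $o(N)$.

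\emph{Part 3.} Put $H=F(G;\xi)$ and $B=\Cov\eta-\Cov H$. This matrix is bounded, by the Poincar\'e inequality. Apply part 1 to $F_\alpha$ and to $F_\alpha F_\gamma$. By locality, this gives $|B_{\alpha\gamma}|\le\bar\varepsilon_\alpha+\bar\varepsilon_\gamma$ for some numbers with $\sum_\alpha\bar\varepsilon_\alpha^2=o(N)$. Therefore
\[
\|B\|_4^4\le2\sum_{\alpha,\gamma}B_{\alpha\gamma}^2(\bar\varepsilon_\alpha^2+\bar\varepsilon_\gamma^2)=o(N),
\]
so $B$ is diffuse. Now $\|B\|_F^2=\Tr(B\Cov\eta)-\Tr(B\Cov H)$, and the first term is $o(N)$ by part 2.

For the second term, let $\hat P,\hat Q$ be the Jacobians of $F$ at $(G;\xi)$. Let primes denote evaluation at an $r$-correlated copy. Then
\[
\Cov H=\int_0^1\E\big[\hat P\Cov(G)\hat P'^{\mathsf T}+\hat Q\hat Q'^{\mathsf T}\big]\,dr .
\]
The term $\hat Q\hat Q'^{\mathsf T}$ contributes $o(N)$ to the trace, as before. Since $\|\Cov G\|_F=O(\sqrt N)$, it remains to show that $\|\E[\hat P'^{\mathsf T}B\hat P]\|_F=o(\sqrt N)$.

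Write $\hat P=\sum_j\diag(d_j)\Pi_j$, with $O(1)$ deterministic sparse matrices $\Pi_j$. Then
\[
\E[\diag(d_j')B\diag(d_k)]=B\circ\Cov(d_j',d_k)+\diag(\E d_j)\,B\,\diag(\E d_k).
\]
The cross-covariance matrix is bounded, by the Poincar\'e inequality. So the first term has Frobenius norm at most $CN^{1/4}\|B\|_4=o(\sqrt N)$. Part 1 and $\E P=0$ give $\|\E d_j\|=o(\sqrt N)$, which handles the second term. \qed

\subsection{Proof of Lemma~\ref{lem:approx}}

Put $R=2/\delta$, and truncate every scalar argument of $F_i$ to $[-R,R]$. By linear growth, the squared change in $F_i$ is at most
\[
C\sum_x x^2\,1\{|x|>R\}\le4C\sum_x(|x|-1/\delta)_+^2,
\]
where $x$ runs over the $O(1)$ scalar arguments. After averaging over $i$, the arguments from $g'$ contribute at most $C\mathcal T(g')$. Those from $a$ contribute at most $C\delta^2$, by the fourth-moment bound.

The truncated functions are bounded and Lipschitz, with a common constant $C_\delta\ge1$. Mollify them at scale $\delta/C_\delta$. This changes them by at most $C\delta$.

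Next, round the truncated $a_i$ to a finite grid of mesh $\delta/C_\delta$. Independently for each $i$, realize the rounded variable as a step function of a standard Gaussian $\xi_i$, with one interval for each grid point. The number and size of the jumps are bounded in terms of $\delta$. Mollifying at a small enough scale, independent of $i$ and $N$, therefore gives a smooth function $q_i$ such that $q_i(\xi_i)$ is within $C\delta/C_\delta$ of the truncated $a_i$ in $L^2$. Substitute $q_i(\xi_i)$ for $a_i$ in the mollified maps to obtain $\Phi$. \qed

\section{Proof of Lemma~\ref{lem:split}}\label{app:split}

Pass to a subsequence along which
\[
m_k=\lim_N N^{-1}\|R-R_{>1/k}\|_F^2
\]
exists for every $k$. These numbers decrease to a limit $m$.

Let $L$ have at most $\Delta$ nonzero entries in each row, with $\Delta$ fixed. Outside the support of $L$, the entries of $R$ of size at most $1/k$ have total squared mass at least $N(m_k-\Delta/k^2-o(1))$. Letting $k\to\infty$ gives
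\begin{equation}\label{eq:best}
\liminf_N N^{-1}\|R-L\|_F^2\ge m .
\end{equation}

Put $S_k=\clip(R_{>1/k})$. For fixed $k$, the matrix $R_{>1/k}$ is sparse. The clipping function, extended to be odd, is $1$-Lipschitz. It can thus be approximated uniformly on bounded intervals by odd polynomials whose degree does not depend on $N$. So $S_k$ is arbitrarily close in operator norm to matrices with $O(1)$ nonzero entries in each row, and \eqref{eq:best} also holds for $L=S_k$.

The matrix $S_k$ is the Frobenius projection of $R_{>1/k}$ onto the operator norm ball of radius $\|R\|_\op$. This ball is convex and contains $R$. Hence
\[
\|R_{>1/k}-S_k\|_F^2\le\|R-R_{>1/k}\|_F^2-\|R-S_k\|_F^2\le N(m_k-m+o(1)).
\]
Choose $k_N\to\infty$ slowly enough that
\[
\|R_{>1/k_N}-S_{k_N}\|_F^2=o(N),\qquad N^{-1}\|R-R_{>1/k_N}\|_F^2\to m .
\]
Put $\varepsilon_N'=1/k_N$. Then $\Psi=R-S_{k_N}$ has norm at most $2\|R\|_\op$. It is the sum of $R-R_{>1/k_N}$ and $R_{>1/k_N}-S_{k_N}$. The fourth powers of the entries of the first matrix sum to at most $CN/k_N^2$. The second has bounded entries and squared Frobenius norm $o(N)$. Thus $\Psi$ is diffuse.

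Finally,
\[
N^{-1}\|R-R_{>1/k}-\Psi\|_F^2=N^{-1}\|S_{k_N}-R_{>1/k}\|_F^2\to m_k-m,
\]
and this tends to zero as $k\to\infty$. \qed

\section{Proof of Lemma~\ref{lem:exist}}\label{app:exist}

Write $\Psi=\off B$ and $x_i=\Var\sR_i$. The diagonal entries of \eqref{eq:B} give
\begin{equation}\label{eq:ward}
\sum_j\Psi_{ij}^2v_j\le b_i\theta_i .
\end{equation}

\emph{A fixed point map.} Parametrize $\tau_i^2=\sigma^2(B-BVB)_{ii}+u_i$, with $u_i\ge0$. This is positive, because $B-BVB=X\T(I+XVX\T)^{-2}X$ and $X$ has no zero column. Consider the continuous map $(v,h,u)\mapsto(v^+,h^+,u^+)$ given by
\[
v_i^+=\frac{\E[\sZ\sE_i]}{\E[\sZ\sS_i]},\qquad h^+=-\Psi\,\E\sR,\qquad u^+=(\Psi\circ\Psi)x .
\]
We have $\sS_i'\ge\kappa\sE_i'\ge0$ and $b_i\sE_i'+\theta_i\sS_i'=1$. So the denominator is positive and $v_i^+\in[0,1/\kappa]$.

Project $(h^+,u^+)$ radially onto a large ball, and apply Brouwer's theorem. We obtain a point at which, for some $\ell\in(0,1]$,
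\[
\E[\sZ\sR_i]=0,\qquad h=-\ell\,\Psi\,\E\sR,\qquad u=\ell\,(\Psi\circ\Psi)x .
\]
We now bound all such points independently of the radius. For a large enough ball, this forces $\ell=1$.

\emph{A bound in mean square.} Put $B_\ell=\ell B+(1-\ell)\diag(b)$. Taking means in \eqref{eq:scalar} gives $\E\sS=-B_\ell\,\E\sR$. Hence
\[
\E\sS=-A_\ell\,\E\sE,\qquad A_\ell=B_\ell^{1/2}\big(I-B_\ell^{1/2}VB_\ell^{1/2}\big)^{-1}B_\ell^{1/2}.
\]
The bound \eqref{eq:theta} also holds for $B_\ell$, so $0\preceq A_\ell\preceq(K/\theta_0)I$.

Since $\E[\sZ\sR_i]=0$, we have
\[
\Cov(\sS_i,\sE_i)=v_i\tau_i^2-b_i\theta_ix_i,\qquad \Var\sE_i\ge\theta_0^2x_i,\qquad \Var\sS_i=\tau_i^2+b_i^2x_i .
\]
Put $\mathcal E=\sum_i\E\sE_i^2$. These relations and \eqref{eq:ward} give
\begin{equation}\label{eq:apriori}
\sum_i\E[\sS_i\sE_i]\le\sigma^2N,\qquad \sum_i\E\sS_i^2\le C(N+\mathcal E).
\end{equation}
Let $e_i^0=\argmin\rho_i-\beta_i$. Strong convexity gives $\sS_i(\sE_i-e_i^0)\ge\kappa(\sE_i-e_i^0)^2$. By \eqref{eq:apriori} and Assumption~\ref{as:rls},
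\[
\kappa\sum_i\E(\sE_i-e_i^0)^2\le\sigma^2N+C\sqrt{N(N+\mathcal E)} .
\]
Thus $\mathcal E\le CN$, and so $\|h\|^2+\sum_iu_i\le CN$. This proves existence, and the bound on $\mathcal E$ for every solution.

\emph{A bound at each site.} Condition on $\beta_j$ and use the Poincar\'e inequality. Since $\sR_j$ is Lipschitz in $\beta_j$, this gives $x_j\le w_j\tau_j^2+C$. Put $m=\max_j\tau_j^2/\omega_j$. By \eqref{eq:fp}, \eqref{eq:stab} and \eqref{eq:ward},
\[
\tau_i^2\le C+m\sum_j\Psi_{ij}^2w_j\omega_j\le C+m\,b_i\theta_i\le C+(1-c_0)\,m\,\omega_i .
\]
Divide by $\omega_i$ and maximize over $i$. This gives $m\le C$, which bounds every $\tau_i$ and $x_i$.

\emph{The scalar systems.} Use the same fixed point argument for one site, with $\tau^2=\sigma^2(b-vb_2)+u$ and $u^+=(b_2-b^2)x$. Here $b-vb_2>0$, because $\mu\ne\delta_0$. The inequality $v(b_2-b^2)\le b\theta$ replaces \eqref{eq:ward}.

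For \eqref{eq:U0}, take $x=\Var\sR$, let $h^+$ be the stated expression for $h$, and put $B_\ell=\ell\lambda_0/(1+v\lambda_0)+(1-\ell)b$. The proof of \eqref{eq:apriori} is unchanged.

For \eqref{eq:U}, fix $h=0$ and take $x=\E\sR^2$. Then $\E[\sS\sE]=v\tau^2-b\theta x$, $\E\sE^2\ge\theta_0^2x$ and $\E\sS^2=\tau^2+b^2x$. These again give \eqref{eq:apriori} with $N=1$, and the rest of the argument is the same. \qed

\end{document}
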